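\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Att}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\pth}{\partial_\theta}
\newcommand{\re}{\operatorname{Re}}
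\newcommand{\dd}{\,\mathrm d}

\allowdisplaybreaks

\begin{document}

\title{\scshape Long-time dynamics of the Kuramoto--Sivashinsky equation:
the global attractors are not uniformly bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional Kuramoto--Sivashinsky equation with period $L$ and zero mean. According to a long-standing conjecture, its global attractor is bounded in the maximum norm by a constant that does not depend on $L$. We disprove this conjecture: for every large $L$, the attractor contains an odd function whose maximum is at least a fixed multiple of $\ln L$. We first establish a spectral gap for periodic stationary points of small amplitude. We then construct trajectories on their unstable manifolds, using norms in which all constants are independent of $L$. Along these trajectories the slope stays small, while Galilean invariance allows the local mean to become large. Finally, we deduce that on the real line there are arbitrarily small initial data whose solutions exist globally and are unbounded.
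\end{abstract}

{\small
\textbf{Keywords:} Kuramoto--Sivashinsky equation, long-time dynamics, global attractor, unstable manifold, modulated periodic waves.\\[1ex]
\textbf{MSC classification:} 35B40, 35B41, 35B45, 35K35, 37L25, 37L30.}

\section{Introduction}

The Kuramoto--Sivashinsky equation was derived in \cite{KT} for phase turbulence in reaction-diffusion systems and in \cite{Siv} for unstable flame fronts. It is now a standard model of spatio-temporal chaos. In one space dimension, it reads
\begin{equation}\label{KS}
 \pt u+u\,\px u+\px^2u+\px^4u=0 .
\end{equation}
Usually $u$ is required to be $L$-periodic in $x$, and the system size $L$ is then the only parameter. The mean of $u$ is conserved. If $u$ is a solution, then so is
\begin{equation}\label{GAL}
 U+u(x-Ut,t)\qquad\text{for every }U\in\R .
\end{equation}
Because of this \emph{Galilean invariance}, the mean is normalized to zero. Periodic solutions satisfy the energy law
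\[
 \frac12\frac{\mathrm d}{\mathrm dt}\int_0^Lu^2\dd x=\int_0^L(\px u)^2\dd x-\int_0^L(\px^2u)^2\dd x .
\]
Thus long waves gain energy and short waves lose it. The nonlinearity transfers enough energy between them to make the system dissipative, and for every $L$ there is a global attractor $\Att^L$. A central question of the theory is how the size of $\Att^L$ depends on $L$.

\paragraph{Upper bounds.}
Nicolaenko, Scheurer and Temam \cite{NST} found an absorbing ball of radius $O(L^{5/2})$ in $L^2(0,L)$ for odd solutions. The symmetry assumption was removed in \cite{Il,Good,CEES}. The bound was lowered to $O(L^{8/5})$ in \cite{CEES}, to $O(L^{3/2})$ in \cite{BG}, and to $o(L^{3/2})$ in \cite{GO}. Otto \cite{Otto} bounded space-time averages of the squares of fractional derivatives of $u$, of order between $1/3$ and $2$, by a power of $\ln L$. This power was reduced in \cite{GJO}.

\paragraph{The uniform boundedness conjecture.}
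In simulations, the amplitude of solutions does not appear to grow with the system size (see, e.g., \cite{WH}). It has long been conjectured that
\begin{equation}\label{CONJ}
 \sup_{L>0}\ \sup_{u\in\Att^L}\norm{u}_{L^\infty}<\infty .
\end{equation}
We refer to \cite{CF,Wit,GF} for discussions of this expectation and its variants. Michelson \cite{Mich} proved such a bound for the stationary points; see also \cite{CF}. Wittenberg \cite{Wit} found stationary shocks with amplitude of order $L$ when a destabilizing linear term is added to the equation. For \eqref{KS} itself, we are not aware of any earlier lower bound that grows with $L$.

We prove that \eqref{CONJ} is false. There are constants $\gamma,L_0>0$ such that
\begin{equation}\label{MAIN}
 \sup_{u\in\Att^L}\norm{u}_{L^\infty}\ge\gamma\ln L\qquad\text{for all }L\ge L_0 .
\end{equation}
This remains true within the class of odd functions. We also answer the corresponding question on the real line in the negative: solutions with bounded initial data need not stay bounded as $t\to\infty$. Two weaker conjectures for the periodic problem, which concern the $L^2$-norm and the $\omega$-limit sets, are not decided here (see Remark~\ref{REM:OPEN}).

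\paragraph{The mechanism.}
The following formal argument motivates the proof. Equation \eqref{KS} has stationary solutions $\Phi(x/J,J)$ of period $2\pi J$, called \emph{rolls}. Consider a slowly modulated roll, and let $X(\theta,t)$ be the position of the point with phase $\theta$. The local period is $2\pi\pth X$, and the local mean of $u$ is $\pt X$. For rolls of small amplitude, the displacement $Y=X-J_0\theta$ satisfies, to leading order, the \emph{elliptic} equation
\begin{equation}\label{WHIT}
 \pt^2Y+c^2\pth^2Y=0,\qquad c^2\approx24 .
\end{equation}
Hence $c\,\pth Y$ and $\pt Y$ are conjugate harmonic functions in $\{t<0\}$. The solution stays locally close to a roll as long as $\pth Y$ is small. By \eqref{GAL}, there is no such restriction on $\pt Y$. The conjugate of a small square wave has logarithmic singularities, and cutting them off at the scale of one roll gives \eqref{MAIN}.

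\paragraph{Contents of this paper.}
In Section~\ref{SEC:PRE}, we introduce the function spaces and prove a product inequality whose constant is independent of $L$. Section~\ref{SEC:ROLL} deals with the rolls and their spectrum. Besides the modes described by \eqref{WHIT}, they have many strongly unstable modes, which we control by a spectral gap. In Section~\ref{SEC:MOD}, we write the equation in coordinates that move with the rolls and solve the linearized problem. Section~\ref{SEC:ATT} contains the proof of \eqref{MAIN}, and Section~\ref{SEC:LINE} treats the real line.

\paragraph{Comparison with the Cahn--Hilliard dynamics.}
Our strategy has a parallel in the work of Garcke, Knopf and Yayla \cite{GKY} on a family of Cahn--Hilliard systems with a kinetic parameter. They describe each global attractor by the unstable manifolds of stationary points which the whole family has in common. They then compare the members of the family in norms that depend on the parameter in such a way that the constants do not. In our setting, the system size is the parameter. A fixed roll is a stationary point for all multiples of its period, and its unstable manifold lies in all the corresponding attractors. In \cite{GKY}, the uniform estimates yield one compact set containing every attractor. Here they yield a piece of the unstable manifold of fixed size in the adapted norm, and this piece is large in $L^\infty$. The Lyapunov functional used in \cite{GKY} has no counterpart here, so the estimates themselves are different, and no theorem of that paper is needed.

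\paragraph{Further related results in the literature.}
The modulation equations for the rolls and their side-band instability are known; see Frisch, She and Thual \cite{FST}, and \cite{BJNRZ}. Taking the phase as the independent variable is a standard device for wave trains \cite{DSSS}. Weights whose radius of analyticity grows linearly in time were used by Duchon and Robert \cite{DR} for vortex sheets, and Caflisch and Orellana \cite{CO} obtained singular vortex sheets by reversing time. Analytic norms were used to justify modulation equations on finite slow time intervals in \cite{DS}. The frequency splitting in Lemma~\ref{LEM:PROD} is Bony's \cite{Bony}.

\section{Preliminaries and important tools}\label{SEC:PRE}

\paragraph{Notation.}
\begin{enumerate}[label=(N\arabic*)]
\item For $N\in\N$, we write $\T_N=\R/2\pi N\Z$ and $\T=\T_1$. For a periodic function $f$ of $\theta$, we denote its mean by $\mean f$, its supremum norm by $|f|_\infty$, and we set $|f|_2=\mean{|f|^2}^{1/2}$. Solutions of \eqref{KS} are real. Other functions may be complex.
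\item We set
\[
 \sigma(\eta):=\eta^2-\eta^4,\qquad \beta:=\tfrac38 .
\]
\item The letter $C$ denotes positive constants that may change from line to line. They never depend on $L$ or $N$.
\end{enumerate}

\paragraph{Preliminaries.}
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:ATT} Equation \eqref{KS} generates a semigroup $\{S^L(t)\}_{t\ge0}$ on the space of $L$-periodic, locally square integrable functions with zero mean. Its trajectories are smooth for $t>0$. It has a global attractor $\Att^L$, that is, a compact invariant set which attracts every bounded set (see \cite{Il,Good,CEES,Temam}). If $u$ is a bounded trajectory defined for all $t\le0$, then $u(0)\in\Att^L$. Indeed, the bounded set $B=\{u(s):s\le0\}$ satisfies $u(0)\in S^L(t)B$ for all $t\ge0$.

\item Let $N\ge2$, and let $G_N=N^{-1}\Z\cap(-\frac12,\frac12]$ with addition modulo $1$. Then $|\xi+\xi'|\le|\xi|+|\xi'|$ on $G_N$. Every $f\in L^2(\T_N)$ has the orthogonal decomposition
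\[
 f=\sum_{\xi\in G_N}f_\xi ,
\]
where $f_\xi$ collects the Fourier modes with frequencies in $\xi+\Z$. The function $e^{-i\xi\theta}f_\xi$ is $2\pi$-periodic, and $(hf)_\xi=\sum_{\xi'}h_{\xi'}f_{\xi-\xi'}$.

\item We divide $G_N$ into the blocks
\[
 I_0=\{0\},\qquad I_j=\{\xi\in G_N: 2^{j-1}\le N|\xi|<2^j\},\quad j\ge1 .
\]
The block $I_j$ has at most $2^j$ elements, and it is empty unless $2^j\le N$. We write $h_{\le j}$ for the sum of all $h_\xi$ with $\xi\in I_0\cup\dots\cup I_j$, and $h_{\le j}=0$ if $j<0$.

\item For $t\le0$, we define the weight
\[
 W(\xi,t):=(1+|\xi||t|)\,e^{\beta|\xi||t|}.
\]
It satisfies $W(\xi+\xi',t)\le W(\xi,t)W(\xi',t)$ and $|\pt W|\le2|\xi|W$. For functions on $\T_N\times(-\infty,0]$, we set
\[
 \norm{f}_\xi^2:=\int_{-\infty}^0W(\xi,t)^2|f(t)|_2^2\dd t,\qquad
 \norm f_\HH^2:=\sup_j\ N\sum_{\xi\in I_j}\norm{f_\xi}_\xi^2 .
\]
The corresponding Banach space is denoted by $\HH$. Its subspace of real functions that are odd in $\theta$ is denoted by $\HH_{\rm odd}$. To measure multipliers on $\HH$, we use
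\[
 [h]:=\sup_{t\le0,\;j}\ 2^{j/2}\Big(\sum_{\xi\in I_j}W(\xi,t)^2|h_\xi(t)|_\infty^2\Big)^{1/2}
 +\sup_{t\le0,\;j}\ |h_{\le j}(t)|_\infty .
\]
In particular, $|h(t)|_\infty\le[h]$.
\end{enumerate}

\paragraph{A product inequality.}
The quantity $[h]$ does not control the sum of the moduli of the Fourier coefficients uniformly in $N$. This matters, since such a control would also bound the conjugate function. Nevertheless, we have the following estimate.

\begin{lemma}[Uniform product inequality]\label{LEM:PROD}
There is an absolute constant $C$ such that
\[
 \norm{hf}_\HH\le C\,[h]\,\norm f_\HH .
\]
Moreover, $\norm{Bf}_\HH\le|B|_\infty\norm f_\HH$ for every $B\in L^\infty(\T)$.
\end{lemma}

\begin{proof}
The second assertion follows from $(Bf)_\xi=Bf_\xi$. For the first one, we set
\[
 F_j(f)(t):=\Big(N\sum_{\xi\in I_j}W(\xi,t)^2|f_\xi(t)|_2^2\Big)^{1/2}.
\]
By Minkowski's inequality in time, it suffices to show for fixed $t$ and $j$ that
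\begin{equation}\label{PROD:1}
 F_j(hf)\le C[h]\sum_l2^{-|l-j|/2}F_l(f).
\end{equation}
Let $h^i=\sum_{\xi\in I_i}h_\xi$, and split $h=h_{\le j-3}+\sum_{i\ge j-2}h^i$.

\emph{Step 1: The terms $h^i$ with $i\ge j-2$.}
Since $W$ is submultiplicative, the sequence $W|(h^if)_\xi|_2$ is bounded by the convolution of $W|h^i_\xi|_\infty$ and $W|f_\xi|_2$. If $|i-j|\le2$, only the blocks $l\le j+3$ of $f$ contribute to $I_j$. Young's inequality $\ell^2*\ell^1\subset\ell^2$ gives
\[
 F_j(h^if)\le2^{-i/2}[h]\sum_{l\le j+3}2^{l/2}F_l(f).
\]
If $i\ge j+3$, only the blocks with $|l-i|\le1$ contribute. From $\ell^2*\ell^2\subset\ell^\infty$ and $\#I_j\le2^j$, we get
\[
 F_j(h^if)\le2^{(j-i)/2}[h]\sum_{|l-i|\le1}F_l(f).
\]

\emph{Step 2: The term $g=h_{\le j-3}$.}
We may assume that $j\ge3$ and that $f$ has components only in $I_{j-1}\cup I_j\cup I_{j+1}$. On this set, $1+|\xi||t|$ varies by a factor of at most $8$. Let $E$ be the operator that multiplies the $\xi$-component by $e^{\beta|\xi||t|}$. Then
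\[
 E(gf)-g\,Ef=\sum_{\xi'}\sum_\xi\big(e^{\beta(|\xi+\xi'|-|\xi|)|t|}-1\big)\,g_{\xi'}\,(Ef)_\xi .
\]
For fixed $\xi'$, the terms of the inner sum are orthogonal. Hence,
\[
 |E(gf)|_2\le\Big(|g|_\infty+\sum_{\xi'}\big(e^{\beta|\xi'||t|}-1\big)|g_{\xi'}|_\infty\Big)|Ef|_2 .
\]
For $x>0$, we have $e^{\beta x}-1\le\min\{x,x^{-1}\}(1+x)e^{\beta x}$. Moreover, $\sum_{\xi'\in I_i}W|h_{\xi'}|_\infty\le[h]$ by the Cauchy--Schwarz inequality. With $x_i=2^i|t|/N$, the sum over $\xi'$ is therefore at most $C[h]\sum_i\min\{x_i,x_i^{-1}\}\le C[h]$. This yields $F_j(gf)\le C[h]\sum_{|l-j|\le1}F_l(f)$, and \eqref{PROD:1} follows.
\end{proof}

\section{Rolls and their spectral properties}\label{SEC:ROLL}

\subsection{A family of stationary points}

The function $\phi(kx)$ is a stationary solution of \eqref{KS} if and only if
\begin{equation}\label{STAT}
 k^4\phi''''+k^2\phi''+k\phi\phi'=0 .
\end{equation}
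The following lemma is a classical instance of bifurcation from a simple eigenvalue \cite{CR}.

\begin{lemma}[Rolls of small amplitude]\label{LEM:ROLL}
For $|a|$ small, there are real solutions $(k_a,\phi_a)\in\R\times H^6(\T)$ of \eqref{STAT} which depend analytically on $a$. The function $\phi_a$ is odd, and
\begin{equation}\label{EXP}
 \phi_a=a\sin\theta-\frac{a^2}{24}\sin2\theta+O(a^3),\qquad k_a=1-\frac{a^2}{96}+O(a^3).
\end{equation}
\end{lemma}

\begin{proof}
We insert $\phi=a(\sin\theta+f)$, where $f\in H^6(\T)$ is odd and orthogonal to $\sin\theta$, and divide by $a$. This gives a polynomial map of $(a,k,f)$ into the odd functions in $H^2(\T)$, which vanishes at $(0,1,0)$. Its derivative in $(k,f)$ at this point is the isomorphism $(\dot k,\dot f)\mapsto2\dot k\sin\theta+\dot f''''+\dot f''$. Hence the analytic implicit function theorem applies.

At order $a^2$, the nonlinearity contributes $\frac12\sin2\theta$. Thus $k_a$ has no linear term, and the coefficient of $a^2\sin2\theta$ is $-\frac1{24}$. The $\sin\theta$-component of \eqref{STAT} then reads $(k_a^4-k_a^2)a+\frac1{48}a^3=O(a^4)$, which gives the expansion of $k_a$.
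\end{proof}

Let $a>0$ be small, and write $k=k_a$, $\phi=\phi_a$ and $J_0=1/k$. Since $\frac{\mathrm d}{\mathrm da}(1/k_a)=\frac a{48}+O(a^2)>0$, we can parametrize the nearby rolls by the reciprocal $J$ of their wave number. This gives an analytic map $J\mapsto\Phi(\cdot,J)\in H^6(\T)$ near $J_0$ such that $\Phi(\cdot,J_0)=\phi$ and $\Phi(x/J,J)$ is a stationary solution. We define the odd function $\psi$ and the number $c>0$ by
\begin{equation}\label{DEF:C}
 \psi:=\partial_J\Phi(\cdot,J_0),\qquad
 c^2:=k\mean{\phi\psi}=k\,\frac{a/2+O(a^2)}{a/48+O(a^2)}=24+O(a).
\end{equation}
In particular, $4\le c\le5$ for small $a$.

\subsection{The spectrum near the origin}

In the variable $\theta=kx$, the linearization of \eqref{KS} at the roll is $\pt-A$, where
\[
 Af=-k^4f''''-k^2f''-k(\phi f)'.
\]
For $|\xi|\le\frac12$, we consider $A_\xi=e^{-i\xi\theta}Ae^{i\xi\theta}$ on $L^2(\T)$ with domain $H^4(\T)$. These operators have compact resolvent, and they depend analytically on $(\xi,a)$ as maps from $H^4(\T)$ to $L^2(\T)$. Thus the Riesz projections of isolated groups of eigenvalues are analytic as well \cite[Chap.~VII]{Kato}. The reflection $\theta\mapsto-\theta$ conjugates $A_\xi$ to $A_{-\xi}$. For $a=0$, the operator $A_\xi$ is self-adjoint with eigenvalues $\sigma(\xi+m)$, $m\in\Z$.

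The principal part $-k^4(\pth+i\xi)^4$ is self-adjoint and non-positive, and the remaining terms have order at most two. A Neumann series therefore gives $\Lambda,C>0$, independent of $\xi$ and of small $a$, such that $\lambda-A_\xi$ is invertible and
\begin{equation}\label{SECT}
 |\lambda|\,|f|_2+\norm f_{H^4}\le C\,|(\lambda-A_\xi)f|_2
 \qquad\text{if }\re\lambda\ge-1\text{ and }|\lambda|\ge\Lambda .
\end{equation}

\begin{lemma}[The spectrum of $A_0$]\label{LEM:A0}
Let $a>0$ be small. Counted with algebraic multiplicity, the eigenvalues of $A_0$ in $\{\re\lambda\ge-1\}$ are $0$, $0$ and $-b$, where $b=\frac{a^2}{24}+O(a^3)>0$. On odd functions, the only such eigenvalue is $-b$. The kernel of $A_0$ is spanned by $\phi'$, and its range consists of all functions with zero mean.
\end{lemma}

\begin{proof}
For $a=0$, the eigenvalue $0$ has the eigenfunctions $1,\cos\theta,\sin\theta$, and all other eigenvalues are at most $-12$. By \eqref{SECT} and perturbation theory, there are three eigenvalues in $\{\re\lambda\ge-1\}$ for small $a$. Exactly one of them, $-b\in\R$, belongs to the odd functions. Differentiating \eqref{STAT} with respect to $a$, we obtain
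\[
 A_0\,\partial_a\phi_a=(\partial_ak_a)\,(4k^3\phi''''+2k\phi''+\phi\phi')=-\frac{a^2}{24}\sin\theta+O(a^3).
\]
On odd functions, the Riesz projection for $-b$ differs by $O(a)$ from the orthogonal projection onto $\sin\theta$. Applying it to this identity gives the expansion of $b$. Next, we have
\begin{equation}\label{JORDAN}
 A_0\phi'=0,\qquad A_01=-k\phi'\ne0 .
\end{equation}
So the other two eigenvalues vanish, and the kernel is spanned by $\phi'$. Since $A_0$ has Fredholm index zero and $\mean{A_0f}=0$ for all $f$, the assertion on the range follows.
\end{proof}

To describe long waves, we introduce
\begin{equation}\label{DEF:CHI}
 \chi(\lambda,\xi):=\lambda+i\xi\psi-k\phi',\qquad
 r(\lambda,\xi):=(\lambda-A_\xi)\chi(\lambda,\xi),\qquad
 \ell(f):=\mean f-\frac{\mean{\phi'f}}{k\mean{(\phi')^2}} .
\end{equation}
As $\psi$ is odd and $\phi'$ is even with zero mean, we have $\ell(\chi(\lambda,\xi))=1+\lambda$. Let $V:=\{w\in H^4(\T):\ell(w)=0\}$. Since $\ell(\phi')\ne0$, Lemma~\ref{LEM:A0} shows that $A_0$ maps $V$ isomorphically onto the functions with zero mean.

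\begin{lemma}[Long waves]\label{LEM:LONG}
Let $a>0$ be small.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function $r$ is a polynomial in $(\lambda,\xi)$ with coefficients in $L^2(\T)$. It has degree two in $\lambda$, it has no terms of total degree less than two, and
\begin{equation}\label{MEAN:R}
 \mean{r(\lambda,\xi)}=\lambda^2-c^2\xi^2-\lambda\,\sigma(k\xi).
\end{equation}
\item There are $\xi_0\in(0,\frac12)$ and $C>0$, depending on $a$, with the following property. For $0<|\xi|\le\xi_0$, there exist $\lambda_\xi\in\C$ and $w^\xi\in V$ such that
\[
 (\lambda_\xi-A_\xi)w^\xi+r(\lambda_\xi,\xi)=0,\qquad
 \big|\lambda_\xi-c|\xi|\big|+\norm{w^\xi}_{H^4}\le C\xi^2,\qquad \re\lambda_\xi\ge2|\xi| .
\]
In particular, $\lambda_\xi$ is an eigenvalue of $A_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{JORDAN}, we have $r(\lambda,0)=\lambda^2$. Differentiating the stationary solution $\Phi(x/J,J)$ with respect to $J$ shows that $A(\psi-k\theta\phi')=0$ on $\R$. Since
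\[
 e^{i\xi\theta}\chi(0,\xi)=-k\phi'+i\xi(\psi-k\theta\phi')+O(\xi^2)
\]
locally in $\theta$, the coefficient of $\xi$ in $r$ vanishes. For any $f\in H^4(\T)$, it holds that
\begin{equation}\label{MEAN:A}
 \mean{(\lambda-A_\xi)f}=\big(\lambda-\sigma(k\xi)\big)\mean f+ik\xi\mean{\phi f}.
\end{equation}
Now \eqref{MEAN:R} follows from $\mean\chi=\lambda$, $\mean{\phi\chi}=i\xi\mean{\phi\psi}$ and \eqref{DEF:C}.

(b) We substitute $\lambda=\xi\nu$ and $w^\xi=\xi^2\tilde w$. The equation becomes
\[
 (\xi\nu-A_\xi)\tilde w+\xi^{-2}r(\xi\nu,\xi)=0 ,
\]
which is polynomial in $(\nu,\tilde w,\xi)$ by (a). At $\xi=0$, it reads $A_0\tilde w=r_2(\nu)$ for a polynomial $r_2$ with $\mean{r_2(\nu)}=\nu^2-c^2$. It therefore has a solution $\tilde w\in V$ for $\nu=\pm c$. At these points, the derivative $(\dot\nu,\dot w)\mapsto\dot\nu\,r_2'(\nu)-A_0\dot w$ is an isomorphism from $\C\times V$ onto $L^2(\T)$, because $\mean{r_2'(\nu)}=2\nu\ne0$. We apply the implicit function theorem, using $\nu=c$ for $\xi>0$ and $\nu=-c$ for $\xi<0$. The eigenfunction $\chi(\lambda_\xi,\xi)+w^\xi$ is non-zero, since $\ell$ takes the value $1+\lambda_\xi$ on it.
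\end{proof}

\subsection{A spectral gap}

The weight $W$ corresponds to the line $\re\lambda=\beta|\xi|$. We now show that this line is free of spectrum. The value $\beta=\frac38$ is chosen so that the line passes through a narrow gap which opens at $|\xi|=\frac12$.

\begin{proposition}[Spectral gap]\label{PROP:GAP}
Let $a>0$ be sufficiently small. If $|\xi|\le\frac12$, $\re\lambda=\beta|\xi|$ and $(\lambda,\xi)\ne(0,0)$, then $\lambda$ is not an eigenvalue of $A_\xi$.
\end{proposition}

\begin{proof}
Otherwise, there is a sequence of counterexamples $(a,\xi,\lambda)$ with $a\searrow0$. We omit the index. By symmetry, we may assume that $\xi\ge0$. By \eqref{SECT}, we may also assume that $(\xi,\lambda)\to(\xi_*,\lambda_*)$. Then $\lambda_*=\sigma(\xi_*+m)=\beta\xi_*$ for some $m\in\Z$.

\emph{Step 1: The case $0<\xi_*<\frac12$.}
In this range, we have
\[
 \frac{\sigma(\xi_*)}{\xi_*}=\xi_*-\xi_*^3<\frac38<(1-\xi_*)^2(2-\xi_*)=\frac{\sigma(\xi_*-1)}{\xi_*},
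\]
and $\sigma(\xi_*+m)<0$ for all other $m$. Hence this case cannot occur.

\emph{Step 2: The case $\xi_*=\frac12$.}
Here $\lambda_*=\frac3{16}$, and the eigenspace of the self-adjoint limit operator is spanned by $1$ and $e^{-i\theta}$. Along a subsequence, normalized eigenfunctions converge in $H^4(\T)$ to a non-zero element of this space. Let $h=\frac12-\xi\ge0$. We may assume that $(h,a)/(h+a)\to(\bar h,\bar a)$.

We project the eigenvalue equation orthogonally onto the limit eigenspace and divide by $h+a$. By \eqref{EXP} and $\sigma'(\frac12)=\frac12$, the quotient $(\lambda-\frac3{16})/(h+a)$ converges to an eigenvalue of
\[
 \begin{pmatrix}-\bar h/2&-\bar a/4\\-\bar a/4&\bar h/2\end{pmatrix}.
\]
These eigenvalues are $\pm(\bar h^2/4+\bar a^2/16)^{1/2}$. They are real, and their modulus is strictly larger than $\beta\bar h$. However, the real part of the quotient converges to $-\beta\bar h$. This is a contradiction.

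\emph{Step 3: The case $\xi_*=0$.}
For $(\xi,a)$ near $(0,0)$, let $p(\lambda)=\lambda^3+p_2\lambda^2+p_1\lambda+p_0$ be the characteristic polynomial of $A_\xi$ on the spectral subspace of its three small eigenvalues. The coefficients are analytic in $(\xi,a)$ and even in $\xi$. For $\xi=0$, Lemma~\ref{LEM:A0} gives $p=\lambda^2(\lambda+b)$. Thus $\xi>0$ along our sequence, and
\[
 p_2=b+O(\xi^2),\qquad p_1=\xi^2\tilde p_1(\xi,a),\qquad p_0=\xi^2\tilde p_0(\xi,a),
\]
where $\tilde p_0$ and $\tilde p_1$ are analytic and even in $\xi$.

For $a=0$, the roots are $\sigma(\xi)=O(\xi^2)$ and $\sigma(\xi\pm1)=\mp2\xi+O(\xi^2)$. Hence $\tilde p_1(0,0)=-4$. For fixed $a>0$, we divide the identity $p(\lambda_\xi)=0$ by $\xi^2$ and let $\xi\to0$. By Lemma~\ref{LEM:LONG}(b), this gives $\tilde p_0(0,a)=-bc^2$. Writing $\lambda=\xi\nu$, we conclude that
\begin{equation}\label{CUBIC}
 \xi^{-2}p(\xi\nu)=q(\nu)+O\big(\xi(a+\xi)(1+|\nu|^2)\big),\qquad
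 q(\nu):=\xi\nu(\nu^2-4)+b(\nu^2-c^2),
\end{equation}
where the implied constant does not depend on $a$.

Along our sequence, $\nu=\beta+is$ with $s\in\R$. We have
\[
 \frac{q(\nu)}{\nu^2-c^2}=b+\xi\Big[\nu+\frac{c^2-4}2\Big(\frac1{\nu+c}+\frac1{\nu-c}\Big)\Big].
\]
For $x>0$, the derivative of $x\mapsto x/(x^2+s^2)$ is at least $-x^{-2}$. Therefore,
\[
 \re\Big(\frac1{\nu+c}+\frac1{\nu-c}\Big)
 =\frac{c+\beta}{(c+\beta)^2+s^2}-\frac{c-\beta}{(c-\beta)^2+s^2}\ge-\frac{2\beta}{c^2-\beta^2}.
\]
Since $b>0$ and $4\le c\le5$, it follows that
\[
 \re\frac{q(\nu)}{\nu^2-c^2}\ge\xi\beta\,\frac{4-\beta^2}{c^2-\beta^2},
 \qquad\text{and hence}\qquad |q(\nu)|\ge C^{-1}\xi\,(1+|\nu|^2)
\]
with an absolute constant. By \eqref{CUBIC}, $p(\lambda)\ne0$ as soon as $a+\xi$ is small. This contradiction completes the proof.
\end{proof}

\emph{From now on, $a>0$ is fixed so small that all results above apply. Constants may depend on $a$.}

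At the origin, the resolvent has a singularity of second order. The next lemma shows that its singular part is a multiple of $\chi$.

\begin{lemma}[Resolvent estimates]\label{LEM:RES}
Let $\re\lambda=\beta|\xi|$, let $\varrho:=|\lambda|+|\xi|$, and let $g\in L^2(\T)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $0<|\xi|\le\xi_0$, there is a unique pair $(y,w)\in\C\times V$ with
\begin{equation}\label{RES:EQ}
 (\lambda-A_\xi)w+y\,r(\lambda,\xi)=g .
\end{equation}
With a constant independent of $\lambda$ and $\xi$, it satisfies
\begin{equation}\label{RES:EST}
 \varrho^2|y|+|\lambda|\,|w|_2+\norm w_{H^4}\le C|g|_2 .
\end{equation}
\item If $\xi_0<|\xi|\le\frac12$, then \eqref{RES:EQ} with $y=0$ has a unique solution $w\in H^4(\T)$, and \eqref{RES:EST} holds. The same is true for $\xi=0$ in the class of odd functions.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{PROP:GAP}, estimate \eqref{SECT} and compactness, for every $\varrho_0>0$ the function $f=(\lambda-A_\xi)^{-1}g$ satisfies
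\begin{equation}\label{RES:FAR}
 (1+|\lambda|)|f|_2+\norm f_{H^4}\le C(\varrho_0)|g|_2\qquad\text{if }\varrho\ge\varrho_0 .
\end{equation}
For $\xi=0$ and odd functions, this holds for all imaginary $\lambda$ by Lemma~\ref{LEM:A0}. This proves (b).

In (a), equation \eqref{RES:EQ} means that $w+y\chi=f$. Its unique solution in $\C\times V$ is given by $y=\ell(f)/(1+\lambda)$ and $w=f-y\chi$. If $\varrho\ge\varrho_0$, then \eqref{RES:FAR} yields $|y|\le C(1+|\lambda|)^{-2}|g|_2$, and \eqref{RES:EST} follows.

It remains to treat $\varrho\le\varrho_0$, where $\varrho_0$ is small. The operator $\lambda-A_\xi$ differs from $-A_0$ by $O(\varrho)$, and $A_0$ is bounded below on $V$. As $|r|_2\le C\varrho^2$, we get
\[
 \norm w_{H^4}\le C\big(|g|_2+\varrho^2|y|\big).
\]
Since $\beta<c$, we have $|\lambda^2-c^2\xi^2|\ge C^{-1}\varrho^2$. Taking the mean of \eqref{RES:EQ} and using \eqref{MEAN:R} and \eqref{MEAN:A}, we obtain
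\[
 \varrho^2|y|\le C\big(|g|_2+\varrho|w|_2+\varrho^3|y|\big).
\]
For small $\varrho_0$, these two inequalities imply \eqref{RES:EST}.
\end{proof}

\section{The equation in modulated coordinates}\label{SEC:MOD}

\subsection{The change of variables}

Let $L$ be large. We set
\begin{equation}\label{DEF:N}
 N:=\Big\lfloor\frac L{2\pi J_0}\Big\rfloor,\qquad
 \kappa_L:=\frac L{2\pi N}-J_0\in\Big[0,\frac{J_0}N\Big].
\end{equation}
For real functions $Y$ and $w$ on $\T_N\times(-\infty,0]$, we write
\[
 X:=(J_0+\kappa_L)\theta+Y,\qquad \kappa:=\kappa_L+\pth Y,\qquad J:=\pth X=J_0+\kappa .
\]
If $|\kappa|$ is small, then $X(\cdot,t)$ is a diffeomorphism of $\R$ with $X(\theta+2\pi N,t)=X(\theta,t)+L$. We can thus define an $L$-periodic function $u$ by
\begin{equation}\label{ANSATZ}
 u\big(X(\theta,t),t\big)=\pt Y+v,\qquad v:=\Phi(\theta,J)+w .
\end{equation}
In the new coordinates, $\px$ becomes $D:=J^{-1}\pth$, and the time derivative at fixed $x$ becomes $\pt-(\pt Y)D$. The left-hand side of \eqref{KS} is therefore equal to
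\begin{equation}\label{DEF:F}
 \FF(Y,w):=\big(\pt+vD+D^2+D^4\big)(\pt Y+v).
\end{equation}
In this expression, $\pt Y$ occurs only through its derivatives. This reflects the Galilean invariance, and it is the reason why $\pt Y$ will not have to be small.

We collect the following functions in a vector $z=z(Y,w)$:
\begin{align*}
 &\text{the \emph{tame} components}&&\pth^iY\ \ (2\le i\le5),\qquad \pth^i\pt Y\ \ (1\le i\le4),\qquad w,\qquad \pth w,\\
 &\text{the \emph{rough} components}&&\pt^2Y,\qquad \pt w,\qquad \pth^iw\ \ (2\le i\le4).
\end{align*}

\begin{lemma}[Structure of the equation]\label{LEM:STRUCT}
For small $|\kappa|$, we have
\begin{equation}\label{STRUCT}
 \FF(Y,w)=\sum_{|\alpha|\ge1}\ \sum_{n\ge0}B_{\alpha,n}(\theta)\,\kappa^nz^\alpha .
\end{equation}
Here $\alpha$ runs through a finite set of multi-indices, and each $z^\alpha$ contains at most one rough factor. The coefficients are $2\pi$-periodic, do not depend on $L$, and satisfy $|B_{\alpha,n}|_\infty\le C^{n+1}$. The sum of the terms with $n=0$ and $|\alpha|=1$ is
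\begin{equation}\label{DEF:L}
 \LL(Y,w):=(\pt-A)\big(w+\pt Y+\psi\,\pth Y-k\phi'Y\big).
\end{equation}
If $Y$ and $w$ are odd in $\theta$, then so are $\FF(Y,w)$ and $\LL(Y,w)$.
\end{lemma}

\begin{proof}
By the chain rule, \eqref{DEF:F} is a polynomial in $z$. Its coefficients are polynomials in $J^{-1}$ and in derivatives of $\Phi$ at $(\theta,J)$ of order at most four. They are therefore analytic in $\kappa$ with values in $C(\T)$. Rough factors occur only in $\pt^2Y+\pt w+(D^2+D^4)w$, which is linear in them. For $z=0$, the polynomial equals
\[
 J^{-1}\Phi\,\pth\Phi+J^{-2}\pth^2\Phi+J^{-4}\pth^4\Phi ,
\]
where $\pth$ acts on the first argument only. This vanishes for every $J$ by \eqref{STAT}, which proves \eqref{STRUCT}.

To identify the linear terms, we take $\kappa_L=0$ and smooth $Y,w$. Let $u^s$ be defined by \eqref{ANSATZ} with $(sY,sw)$ in place of $(Y,w)$. Then $u^0$ is the roll, and at $x=J_0\theta$ we have
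\[
 \partial_su^s\big|_{s=0}=w+\pt Y+\psi\,\pth Y-k\phi'Y .
\]
Since $u^0$ solves \eqref{KS}, the derivative of $\FF(sY,sw)$ at $s=0$ is \eqref{DEF:L}. The last assertion holds because $\Phi$ is odd in $\theta$, and $J$ is even whenever $Y$ is odd.
\end{proof}

\subsection{Uniform estimates for the nonlinearity}

We consider pairs $Z=(Y,w)$ in which $Y$ has the form
\[
 Y(\theta,t)=\sum_{\xi\in G_N,\ 0<|\xi|\le\xi_0}y_\xi(t)\,e^{i\xi\theta}.
\]
We put $y_\xi=0$ for all other $\xi\in G_N$, and define
\begin{align*}
 M_\xi(Z)&:=\norm{y_\xi''}_\xi+|\xi|\,\norm{y_\xi'}_\xi+\xi^2\norm{y_\xi}_\xi
 +\norm{\pt w_\xi}_\xi+\sum_{i=0}^4\norm{\pth^iw_\xi}_\xi,\\
 \norm Z_*^2&:=\sup_j\ N\sum_{\xi\in I_j}M_\xi(Z)^2,\qquad\qquad
 \norm Z_\ZZ:=\norm Z_*+\sup_{t\le0,\;j}\ |(\pth Y)_{\le j}(t)|_\infty .
\end{align*}
Let $\ZZ$ be the Banach space of all such pairs that are real, odd in $\theta$, and have finite norm.

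\begin{lemma}[Embedding inequalities]\label{LEM:EMB}
Let $Z=(Y,w)\in\ZZ$. Then the following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every component $h$ of $z$ satisfies $\norm h_\HH\le\norm Z_*$.
\item Every tame component $h$ satisfies $[h]\le C\norm Z_*$. Moreover, $[\pth Y]\le C\norm Z_\ZZ$.
\item It holds that $|\pt Y(t)|_\infty\le C\ln N\,\norm Z_*$ for all $t\le0$.
\item The functions $Y$, $\pth Y$, $\pt Y$ and $w$ converge to zero uniformly as $t\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (a) follows from the definitions. Since $|\pt W|\le2|\xi|W$, any scalar function $f$ of time satisfies
\[
 \sup_{t\le0}W^2|f|^2\le C\big(|\xi|\,\norm f_\xi^2+\norm f_\xi\norm{f'}_\xi\big).
\]
Applying this to $y_\xi'$ and $\xi y_\xi$, we obtain
\begin{equation}\label{TR:Y}
 W\big(|y_\xi'|+|\xi y_\xi|\big)\le C|\xi|^{-1/2}M_\xi(Z).
\end{equation}
The function $We^{-i\xi\theta}w_\xi$ belongs to $H^1(-\infty,0;L^2(\T))\cap L^2(-\infty,0;H^4(\T))$, with norm at most $CM_\xi(Z)$. It is thus continuous with values in $H^2(\T)$, it tends to zero as $t\to-\infty$, and
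\begin{equation}\label{TR:W}
 W\big(|w_\xi|_\infty+|\pth w_\xi|_\infty\big)\le CM_\xi(Z).
\end{equation}
As $G_N$ is finite, (d) follows.

By \eqref{TR:Y} and \eqref{TR:W}, every tame component $h$ satisfies $W|h_\xi|_\infty\le CM_\xi(Z)$. Hence,
\[
 \sum_{\xi\in I_j}|h_\xi|_\infty\le2^{j/2}\Big(\sum_{\xi\in I_j}W^2|h_\xi|_\infty^2\Big)^{1/2}\le C\Big(\frac{2^j}N\Big)^{1/2}\norm Z_* .
\]
Summing over $2^j\le N$ gives $[h]\le C\norm Z_*$. Finally, $|\xi|\ge2^{j-1}/N$ on $I_j$ for $j\ge1$. So \eqref{TR:Y} implies
\begin{equation}\label{BLOCK}
 \sum_{\xi\in I_j}W\big(|y_\xi'|+|\xi y_\xi|\big)
 \le2^{j/2}\Big(\sum_{\xi\in I_j}W^2\big(|y_\xi'|+|\xi y_\xi|\big)^2\Big)^{1/2}\le C\norm Z_* .
\end{equation}
This yields the bound on $[\pth Y]$. It also yields (c), since at most $C\ln N$ blocks are non-empty.
\end{proof}

\begin{proposition}[Uniform Lipschitz estimate]\label{PROP:NL}
Let $\NN:=\FF-\LL$. There are $\delta_0,C>0$ with the following property. If $\kappa_L\le\delta\le\delta_0$, then $\NN$ maps the ball $\{\norm Z_\ZZ\le\delta\}$ into $\HH_{\rm odd}$, we have $\NN(0)=0$, and on this ball
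\[
 \norm{\NN(Z_1)-\NN(Z_2)}_\HH\le C\delta\,\norm{Z_1-Z_2}_\ZZ .
\]
\end{proposition}

\begin{proof}
The map $\NN$ is the sum of the terms in \eqref{STRUCT} with $d:=n+|\alpha|\ge2$. In each of them, we single out one factor of $z^\alpha$, choosing the rough factor if there is one. We estimate this factor in $\HH$ by Lemma~\ref{LEM:EMB}(a). Each of the other $d-1$ factors is either tame or equal to $\kappa$. By Lemma~\ref{LEM:PROD} and Lemma~\ref{LEM:EMB}(b), it acts on $\HH$ with norm at most $C\delta$.

Replacing the factors of $Z_1$ by those of $Z_2$ one at a time, we bound the difference of the corresponding terms by
\[
 d\,C^{n+1}(C\delta)^{d-1}\norm{Z_1-Z_2}_\ZZ .
\]
For small $\delta_0$, the sum of these bounds over $\alpha$ and $n$ is at most $C\delta\norm{Z_1-Z_2}_\ZZ$. Since $|\kappa|\le C\delta$, the series also converges pointwise, so its sum in $\HH$ is indeed $\FF-\LL$.
\end{proof}

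\subsection{The linearized problem}

By \eqref{DEF:L} and \eqref{DEF:CHI}, for $y=y(t)$ and $2\pi$-periodic $w$ we have
\begin{equation}\label{FIBRE}
 \LL\big(e^{i\xi\theta}y,\,e^{i\xi\theta}w\big)=e^{i\xi\theta}\big((\pt-A_\xi)w+r(\pt,\xi)y\big).
\end{equation}
In particular, Lemma~\ref{LEM:LONG}(b) provides the complex solutions
\begin{equation}\label{HOM}
 Q_\xi:=e^{\lambda_\xi t+i\xi\theta}(1,w^\xi),\qquad \LL Q_\xi=0,\qquad M_\xi(Q_\xi)\le C|\xi|^{3/2},
 \qquad0<|\xi|\le\xi_0 .
\end{equation}
The estimate holds because $W|e^{\lambda_\xi t}|\le Ce^{-|\xi||t|}$ for $t\le0$.

Complex conjugation and the reflection $\theta\mapsto-\theta$ commute with $\LL$ and preserve all our norms. We may therefore construct complex solutions first and then take the odd part of their real part.

\begin{proposition}[A uniformly bounded right inverse]\label{PROP:INV}
There is a linear operator $\RR:\HH_{\rm odd}\to\ZZ$ such that
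\[
 \LL\RR g=g\qquad\text{and}\qquad\norm{\RR g}_\ZZ\le C\norm g_\HH .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: A solution for each $\xi$.}
Let $\xi\in G_N$ with $0<|\xi|\le\xi_0$. We extend $e^{-i\xi\theta}g_\xi$ by zero to $t>0$, and we denote its Laplace transform on the line $\lambda=\beta|\xi|+is$ by $\hat g(s)$. By Plancherel's theorem, $\norm{g_\xi}_\xi^2$ is comparable to
\[
 \int_\R\big(|\hat g|_2^2+\xi^2|\partial_s\hat g|_2^2\big)\dd s .
\]
Let $(\hat y,\hat w)(s)$ solve \eqref{RES:EQ} with right-hand side $\hat g(s)$. Then $\partial_s(\hat y,\hat w)$ solves \eqref{RES:EQ} with right-hand side $\partial_s\hat g-i\hat w-i\hat y\,\partial_\lambda r$. Since $|\partial_\lambda r|_2\le C\varrho$ and $|\xi|\le\min\{1,\varrho\}$, estimate \eqref{RES:EST} gives
\[
 |\xi|\,|\hat w+\hat y\,\partial_\lambda r|_2\le C|\hat g|_2 .
\]
We apply \eqref{RES:EST} once more. It follows that the functions
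\[
 \lambda^2\hat y,\qquad \xi\lambda\hat y,\qquad \xi^2\hat y,\qquad \lambda\hat w,\qquad \pth^i\hat w\quad(0\le i\le4),
\]
as well as their images under $|\xi|\partial_s$, are bounded in $L^2(\T)$ by $C(|\hat g|_2+|\xi||\partial_s\hat g|_2)$. We invert the transform, multiply by $e^{i\xi\theta}$ and restrict to $t\le0$. By \eqref{FIBRE}, this gives a solution of $\LL Z=g_\xi$ with
\begin{equation}\label{INV:1}
 M_\xi(Z)\le C\norm{g_\xi}_\xi .
\end{equation}
For the remaining $\xi\in G_N$, the same argument works with $y_\xi=0$ by Lemma~\ref{LEM:RES}(b). Here we use that $g_0$ is odd.

\emph{Step 2: The final condition.}
For $0<|\xi|\le\xi_0$, we subtract $y_\xi(0)Q_\xi$ from this solution. By \eqref{TR:Y}, we have $|y_\xi(0)|\le C|\xi|^{-3/2}M_\xi(Z)$. Thus \eqref{INV:1} remains valid, due to \eqref{HOM}. We sum over $\xi$, take the odd part of the real part, and call the result $\RR g=Z=(Y,w)$. Then
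\[
 \LL Z=g,\qquad \norm Z_*\le C\norm g_\HH,\qquad Y(\cdot,0)=0 .
\]

\emph{Step 3: The bound on $\pth Y$.}
Fix $t<0$, and let $x_j=2^j|t|/N$. Since $y_\xi(0)=0$, we have $|\xi y_\xi(t)|\le|t|^{1/2}M_\xi(Z)$. Hence,
\[
 \sum_{\xi\in I_j}|\xi y_\xi(t)|\le x_j^{1/2}\norm Z_* .
\]
On the other hand, $W\ge x_j/2$ on $I_j$ for $j\ge1$. By \eqref{BLOCK}, the same sum is therefore at most $Cx_j^{-1}\norm Z_*$. We conclude that
\[
 \sum_\xi|\xi y_\xi(t)|\le C\norm Z_*\sum_j\min\{x_j^{1/2},x_j^{-1}\}\le C\norm Z_* .
\]
This bounds the second part of $\norm Z_\ZZ$.
\end{proof}

The next lemma shows that the logarithm in Lemma~\ref{LEM:EMB}(c) is attained on the kernel of $\LL$.

\begin{lemma}[A solution with large velocity]\label{LEM:KER}
There is $\gamma_0>0$ such that for every large $N$, there exists $Z^0=(Y^0,w^0)\in\ZZ$ with
\[
 \LL Z^0=0,\qquad \norm{Z^0}_\ZZ\le1,\qquad \pt Y^0\big(\tfrac{\pi N}2,0\big)\ge\gamma_0\ln N .
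\]
\end{lemma}

\begin{proof}
Let $Z=(Y,w)$ be the odd part of the real part of
\[
 -i\sum_{1\le m\le\xi_0N}\frac N{m^2}\,\sin\Big(\frac{m\pi}2\Big)\,Q_{m/N}.
\]
Then $\LL Z=0$. By \eqref{HOM}, we have $M_{\pm m/N}(Z)\le C(Nm)^{-1/2}$, and thus $\norm Z_*\le C$. Explicitly,
\[
 Y=\sum_{1\le m\le\xi_0N}\frac N{m^2}\,\sin\Big(\frac{m\pi}2\Big)\sin\Big(\frac{m\theta}N\Big)\re e^{\lambda_{m/N}t}.
\]
The functions $(\pth Y)_{\le j}$ are therefore partial sums of
\[
 \sum_{1\le m\le\xi_0N}\frac{\sin\big(m(\frac\pi2+\frac\theta N)\big)+\sin\big(m(\frac\pi2-\frac\theta N)\big)}{2m}\,\re e^{\lambda_{m/N}t}.
\]
For $0<\xi\le\xi_0$ and $t\le0$, we have $|e^{\lambda_\xi t}-e^{c\xi t}|\le C\xi^2|t|e^{-2\xi|t|}\le C\xi$. Replacing the last factor by $e^{cmt/N}$ thus changes each partial sum by at most $C$. The new factors lie in $[0,1]$ and are non-increasing in $m$. Since the partial sums of $\sum_m m^{-1}\sin(mx)$ are uniformly bounded, summation by parts shows that $|(\pth Y)_{\le j}|_\infty\le C$. Hence $\norm Z_\ZZ\le C$.

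Finally, $\re\lambda_\xi\ge2|\xi|$ implies
\[
 \pt Y\big(\tfrac{\pi N}2,0\big)
 =\sum_{\substack{m\le\xi_0N\\ m\text{ odd}}}\frac N{m^2}\,\re\lambda_{m/N}
 \ge\sum_{\substack{m\le\xi_0N\\ m\text{ odd}}}\frac2m\ge\ln(\xi_0N).
\]
Dividing $Z$ by a constant completes the proof.
\end{proof}

\section{Unboundedness of the family of global attractors}\label{SEC:ATT}

We can now construct the trajectories described in the introduction.

\begin{theorem}[Large states on the unstable manifold of a small roll]\label{THM:MAIN}
For every $\varepsilon>0$, there are $\gamma,L_0>0$ with the following property. For every $L\ge L_0$, there exist a smooth, bounded, odd, $L$-periodic solution $u$ of \eqref{KS} on $\R\times(-\infty,0]$ and a stationary solution $u_{-\infty}$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\norm{u_{-\infty}}_{L^\infty}\le\varepsilon$, and $u(t)\to u_{-\infty}$ uniformly as $t\to-\infty$;
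\item $\norm{\px u(t)}_{L^\infty}\le\varepsilon$ for all $t\le0$;
\item $\max_xu(x,0)\ge\gamma\ln L$.
\end{enumerate}
\end{theorem}

\begin{proof}
We fix the amplitude $a$ in Section~\ref{SEC:ROLL} so small that, in addition, $|\phi|_\infty+k|\phi'|_\infty\le\varepsilon/2$. Let $\delta\in(0,\delta_0]$ be small and independent of $L$. We assume that $L$ is so large that $\kappa_L\le\delta$ and Lemma~\ref{LEM:KER} applies.

\emph{Step 1: The fixed point.}
By Propositions~\ref{PROP:NL} and~\ref{PROP:INV}, the map
\[
 Z\mapsto\tfrac\delta2Z^0-\RR\NN(Z)
\]
has Lipschitz constant at most $C\delta$ on the ball $\{\norm Z_\ZZ\le\delta\}$. It sends $0$ to a point of norm at most $\delta/2$. For small $\delta$, it is therefore a contraction of this ball. Its fixed point $Z=(Y,w)$ satisfies
\begin{equation}\label{FIX}
 \FF(Z)=\LL Z+\NN(Z)=0,\qquad \norm{Z-\tfrac\delta2Z^0}_\ZZ\le C\delta^2 .
\end{equation}

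\emph{Step 2: Return to the original variables.}
Since $|\kappa|\le C\delta$, formula \eqref{ANSATZ} defines an odd, $L$-periodic function $u$. The function $Y$ is a trigonometric polynomial in $\theta$ with coefficients in $H^2(-\infty,0)$. Hence $(\theta,t)\mapsto(X,t)$ is a $C^1$-diffeomorphism, and all $\theta$-derivatives of $X$ are bounded. The chain rule shows that $u$ lies, locally in time, in $H^1(L^2)\cap L^2(H^4)$. By \eqref{FIX}, it solves \eqref{KS} almost everywhere. Thus $u$ is a trajectory of $S^L$, and in particular it is smooth.

By Lemma~\ref{LEM:EMB}, $u$ is bounded, and as $t\to-\infty$ it converges uniformly to the roll
\[
 u_{-\infty}(x)=\Phi\Big(\frac x{J_0+\kappa_L},\,J_0+\kappa_L\Big).
\]
We have $\norm{u_{-\infty}}_{L^\infty}\le|\phi|_\infty+C\delta$. Moreover, Lemma~\ref{LEM:EMB}(b) gives
\[
 \px u=J^{-1}\Big(\pth\pt Y+(\pth\Phi)(\theta,J)+(\partial_J\Phi)(\theta,J)\,\pth^2Y+\pth w\Big)=k\phi'(\theta)+O(\delta).
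\]
For small $\delta$, this proves (i) and (ii).

\emph{Step 3: The lower bound.}
Let $\theta_*=\pi N/2$. By \eqref{FIX}, Lemma~\ref{LEM:KER} and Lemma~\ref{LEM:EMB}(c), we have
\[
 u\big(X(\theta_*,0),0\big)\ge\pt Y(\theta_*,0)-C\ge\big(\tfrac12\gamma_0\delta-C\delta^2\big)\ln N-C .
\]
We fix $\delta$ so small that the bracket is at least $\gamma_0\delta/4$. In view of \eqref{DEF:N}, assertion (iii) then holds with $\gamma=\gamma_0\delta/8$ for all large $L$.
\end{proof}

\begin{corollary}[Failure of uniform boundedness]\label{COR:ATT}
There are $\gamma,L_0>0$ such that for all $L\ge L_0$, the global attractor $\Att^L$ contains an odd function $u$ with
\[
 \norm u_{L^\infty}\ge\gamma\ln L .
\]
In particular, \eqref{CONJ} is false. Every ball in $L^\infty$ that is centered at zero and absorbs all bounded sets under $S^L$ has radius at least $\gamma\ln L$.
\end{corollary}

\begin{proof}
Odd periodic functions have zero mean. Hence the first assertion follows from Theorem~\ref{THM:MAIN} with $\varepsilon=1$ and \ref{P:ATT}. Every absorbing set contains $\Att^L$, because $\Att^L$ is bounded and invariant.
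\end{proof}

\begin{remark}\label{REM:OPEN}
Two weaker conjectures are not settled by Corollary~\ref{COR:ATT}. The first is the bound $\norm u_{L^2(0,L)}\le CL^{1/2}$ on $\Att^L$, together with its time-averaged form. Our mechanism does not contradict it, since passing to the conjugate function is a bounded operation in $L^2$. The second is a uniform bound on $\limsup_{t\to\infty}\norm{u(t)}_{L^\infty}$ for individual periodic solutions. This concerns only the $\omega$-limit sets, and we do not know whether our trajectories return to large amplitudes. We also do not know whether the rate $\ln L$ is optimal.
\end{remark}

\section{Unbounded solutions on the real line}\label{SEC:LINE}

On the real line, infinitely many of the above events can take place in a single solution. Let $K_t$ be the kernel with Fourier transform $e^{t\sigma(\eta)}$. Rescaling $\eta$ by $t^{1/4}$ shows that
\begin{equation}\label{KERNEL}
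 |\px^iK_t(x)|\le C_{i,T}\,t^{-(1+i)/4}\big(1+t^{-1/4}|x|\big)^{-3},\qquad0<t\le T .
\end{equation}
For bounded continuous $u_0$, we understand \eqref{KS} in the mild form
\begin{equation}\label{MILD}
 u(t)=K_t*u_0-\frac12\int_0^t\px K_{t-s}*u(s)^2\dd s .
\end{equation}
By \eqref{KERNEL} and the contraction principle, there is a unique local solution. It is smooth with bounded derivatives for positive times, and it can be continued as long as it stays bounded. For completeness, we first exclude blow-up by a standard weighted energy estimate.

\begin{lemma}[Global existence]\label{LEM:GLOB}
The solution of \eqref{MILD} exists for all $t\ge0$, and it is bounded on $\R\times[0,T]$ for every $T>0$.
\end{lemma}

\begin{proof}
For $R\ge1$ and $x_0\in\R$, let $\rho(x)=(1+(x-x_0)^2/R^2)^{-1/2}$. We set $g=\rho u$ and $E=\norm g_{L^2(\R)}^2$. We test \eqref{KS} with $\rho^2u$ and use $|\rho'|\le\rho^2/R$ and $|\rho''|\le C\rho$. Together with the Gagliardo--Nirenberg inequality, this gives
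\[
 E'+\norm{\px^2g}_{L^2}^2\le CE+CR^{-1}\norm g_{L^3}^3\le CE+CR^{-1}E^{11/8}\norm{\px^2g}_{L^2}^{1/4}.
\]
By Young's inequality, $E'\le CE\,\big(1+(E/R^2)^{4/7}\big)$. Moreover, $E(0)\le\pi R\norm{u_0}_{L^\infty}^2$. Given $T$, we can thus choose $R$ so large that $E\le R^2$ for all $x_0$ and all $t\le T$ in the interval of existence. Hence $u^2$ is uniformly bounded in $L^1(x_0,x_0+1)$. By \eqref{KERNEL}, the integrand in \eqref{MILD} is then at most a constant times $(t-s)^{-1/2}$, and the assertion follows.
\end{proof}

\begin{theorem}[Unbounded growth from small data]\label{THM:LINE}
For every $\varepsilon>0$, there is $u_0\in C^\infty(\R)$ with $\norm{u_0}_{L^\infty}\le\varepsilon$ and $u_0(x)\to0$ as $|x|\to\infty$, such that the corresponding global solution of \eqref{KS} satisfies
\[
 \limsup_{t\to\infty}\norm{u(t)}_{L^\infty(\R)}=\infty .
\]
\end{theorem}

\begin{proof}
Let $n\in\N$. We apply Theorem~\ref{THM:MAIN} with $\varepsilon/(2n)$ and a large period, and we shift the solution in space and time. This gives a smooth periodic solution $v_n$ on $\R\times[0,T_n]$ with
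\[
 \norm{v_n(\cdot,0)}_{L^\infty}\le\varepsilon/n,\qquad v_n(0,T_n)\ge n+1 .
\]
Suppose that $u$ is a solution with $|u|\le n$ on $\R\times[0,T_n]$ and $u(\cdot,0)=v_n(\cdot,0)$ on $[-R,R]$. Let
\[
 d(t):=\sup_{x\in\R}\frac{|u(x,t)-v_n(x,t)|}{1+|x|}.
\]
By \eqref{MILD} and \eqref{KERNEL}, we have
\[
 d(t)\le\frac{C_n}{1+R}+C_n\int_0^t(t-s)^{-1/4}d(s)\dd s,\qquad 0\le t\le T_n,
\]
where $C_n$ does not depend on $u$ or $R$. The singular Gronwall lemma shows that $d(T_n)<1$ if $R=R_n$ is large enough. This contradicts $v_n(0,T_n)-u(0,T_n)\ge1$. Hence no solution whose initial datum agrees with $v_n(\cdot,0)$ on $[-R_n,R_n]$ is bounded by $n$.

We now choose cut-off functions $\zeta_n\in C_c^\infty(\R;[0,1])$ with $\zeta_n=1$ on $[-R_n,R_n]$, and we set
\[
 u_0(x):=\sum_{n\in\N}\zeta_n(x-x_n)\,v_n(x-x_n,0).
\]
Here the points $x_n$ are chosen so that the supports of the summands are disjoint and move to infinity. Then $u_0$ has the stated properties. By translation invariance, the corresponding solution is not bounded by any $n$. In view of Lemma~\ref{LEM:GLOB}, this proves the theorem.
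\end{proof}

\end{document}
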